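\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On stationary measures for random compositions\\ of trigonometric shears}
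\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random compositions of finitely many torus diffeomorphisms from the
group generated by affine maps and trigonometric shears. We prove that every
stationary measure is invariant, unless the maps are simultaneously conjugate to
affine ones. No symmetry of the random walk and no condition on the size of the
shears is required. The proof combines measure rigidity on surfaces with growth
estimates for entire curves. As an application, we classify the stationary
measures of the standard map for every non-zero coupling and every non-trivial
finitely supported noise, and determine exactly when it expands on average. This
yields exponential mixing under arbitrarily small two-valued noise.
\end{abstract}

\section{Introduction}

The \emph{trigonometric shear group} $\cG$ is the group of diffeomorphisms of
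$\T^2=\R^2/\Z^2$ generated by the affine group
$\cA=\mathrm{GL}(2,\Z)\ltimes\T^2$ and the shears
\begin{equation}
 S_\varphi(x,y)\ =\ (x+\varphi(y),\,y),
\end{equation}
where $\varphi$ is a real $1$-periodic trigonometric polynomial. Its elements
preserve the Lebesgue measure $\Leb$, and they approximate all Hamiltonian
diffeomorphisms of the torus \cite{BT}. The group contains many of the usual
models of conservative dynamics, in particular the \emph{standard maps}
\begin{equation}\label{e.standard}
 f_{K,c}(x,y)\ =\ \bigl(y,\ 2y-x+K\sin(2\pi y)+c\bigr),\qquad K,c\in\R .
\end{equation}
A single such map may have invariant circles, elliptic islands and horseshoes,
and hence a very large set of invariant measures. Our aim is to describe what
remains of this when several maps are composed at random.

Throughout, $\nu$ is a finitely supported probability measure on $\cG$, and
$\Gamma$ is the group generated by its support. A probability measure $\mu$ on
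$\T^2$ is \emph{stationary} if $\mu=\sum_f\nu(f)f_*\mu$. Following Furstenberg
\cite{Fu}, the action is called \emph{$\nu$-stiff} if every stationary measure
is $\Gamma$-invariant. For Zariski dense groups of linear automorphisms,
stiffness was established by Bourgain, Furman, Lindenstrauss and Mozes
\cite{BFLM} and by Benoist and Quint \cite{BQ}. For area-preserving surface
diffeomorphisms, Brown and Rodriguez Hertz \cite{BRH} reduced the problem to
stationary measures whose stable direction does not depend on the random
sequence. This case can be excluded when explicit expansion estimates are
available \cite{Ch}. Cantat and Dujardin \cite{CD1} treated it for automorphisms
of projective surfaces, by means of the action on cohomology and the associated
limit currents. See \cite{CDM,Ne} for results on Markov surfaces and on
polynomial automorphisms of the plane. The non-affine elements of $\cG$ are
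transcendental, so that these algebraic tools do not apply to them.

We call $\Gamma$ \emph{non-affine} if it is not conjugate in $\cG$ to a subgroup
of $\cA$. Our main result settles the stiffness problem for all finitely
supported random walks on such groups.

\begin{thm}\label{t.stiff}
If $\Gamma$ is non-affine, then every stationary measure is $\Gamma$-invariant.
\end{thm}

The hypothesis cannot be omitted. If $M\in\mathrm{SL}(2,\Z)$ is hyperbolic and
$v$ is a contracted eigenvector, then the maps $z\mapsto Mz$ and $z\mapsto Mz+v$
have a self-similar stationary measure on the line $\R v$, which is not
invariant.

The invariant measures can in turn be classified when $\Gamma$ contains enough
integrable maps. Given $g\in\cG$, a \emph{twist along the circles}
$g^{-1}(\T^1\times\{y\})$ is a map $g^{-1}\circ S\circ g$, where
$S(x,y)=(x+\tau(y),y)$ and $\tau(y)=ky+\varphi(y)$ is non-constant, with
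$k\in\Z$ and $\varphi$ as above. We call a finite $\Gamma$-orbit $O$
\emph{degenerate} if the derivative action of $\Gamma$ on $O\times\RP$ preserves
a probability measure. Finally, $\nu$ is \emph{expanding on average} if there
exists $N\in\N$ such that
\begin{equation}\label{e.expanding}
 \sum_g\nu^{*N}(g)\,\log\|Dg(z)v\|\ >\ 0
\end{equation}
for all $z\in\T^2$ and all unit vectors $v$.

\begin{thm}\label{t.twists}
Suppose that $\Gamma$ is non-affine and contains twists along two different
families of circles. Then
\begin{itemize}
\item[(i)] the ergodic stationary measures are $\Leb$ and the uniform measures
on finite $\Gamma$-orbits;
\item[(ii)] the top Lyapunov exponent of $\Leb$ is positive;
\item[(iii)] if no finite orbit is degenerate, then $\nu$ is expanding on
average.
\end{itemize}
\end{thm}

This applies to random standard maps. For large $K$, Blumenthal, Xue and Young
\cite{BXY} obtained lower bounds on the Lyapunov exponent under small uniformly
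distributed noise. More recent results for continuously distributed noise can be
found in \cite{DLG,LS}. When the noise takes finitely many values, stationary
measures have no a priori regularity. Here the closest earlier result that we
know of is due to Chung \cite[Theorem A]{Ch}, who proved expansion on average
when $K$ is large and $c$ ranges over a sufficiently long arithmetic progression
with step at least of order $K^{-1+\delta}$. The next statement removes the
restrictions on the coupling, on the number of maps and on their distance.

\begin{thm}\label{t.standard}
Suppose that $\supp\nu$ consists of $q\geq2$ distinct maps $f_i=f_{K_i,c_i}$,
with $K_1\neq0$. Then (i) and (ii) of Theorem~\ref{t.twists} hold. Moreover,
$\nu$ is expanding on average if and only if the four-point set
$\{1/4,3/4\}^2$ contains no $\Gamma$-orbit.
\end{thm}

Combined with the theorems of Chung and of DeWitt and Dolgopyat recalled in
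Theorem~\ref{t.consequences}, this gives for instance the following.

\begin{cor}\label{c.mixing}
Let $K\neq0$ and $0<c<1/2$, and choose between $f_{K,0}$ and $f_{K,c}$ by
independent tosses of a fair coin. Then almost every sequence of compositions
mixes H\"older observables exponentially fast with respect to $\Leb$, and every
orbit of the group generated by the two maps is finite or dense.
\end{cor}

The proof of Theorem~\ref{t.stiff} follows the scheme of \cite[Section 9]{CD1}.
One first shows that stable manifolds depend on the random sequence, and then
passes from manifolds to directions by studying tangencies. The new part is the
first step. As in Ushiki's theorem on saddle connections \cite{Us}, we use that
stable manifolds extend to entire curves. We prove that any given non-constant
entire curve grows like a tower of exponentials along a typical random sequence,
provided that $\Gamma$ acts non-elementarily on a certain tree
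(Theorem~\ref{t.escape}). The curve can therefore be a stable manifold only for
a null set of sequences.

Section~\ref{s.prelim} lists the results that we use from the literature. In
Section~\ref{s.group} we derive the basic growth estimate and describe the
subgroups of $\cG$. Section~\ref{s.escape} treats random images of entire
curves, and Section~\ref{s.stiff} completes the proof of stiffness.
Theorems~\ref{t.twists} and~\ref{t.standard} are proved in
Section~\ref{s.twists}, and Section~\ref{s.questions} mentions what is left
open. A technical lemma on partitions is deferred to the appendix.

\section{Preliminaries}\label{s.prelim}

\subsection{Stationary measures and Lyapunov exponents}

Let $\Omega$ be the space of sequences $\omega=(\omega_0,\omega_1,\dots)$ in
$\supp\nu$, with the product measure $\PP$ and the shift $\sigma$. We write
\[
 f^n_\omega=\omega_{n-1}\circ\dots\circ\omega_0,\qquad
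 F(\omega,z)=(\sigma\omega,\omega_0(z)).
\]
A measure $\mu$ is stationary if and only if $m=\PP\times\mu$ is $F$-invariant,
and it is called ergodic if $m$ is ergodic. Every stationary measure is an
average of ergodic ones. Since area is preserved, the Lyapunov exponents of an
ergodic stationary measure are $\pm\chi$, with $\chi=\chi(\mu)\geq0$. If
$\chi>0$, we denote the stable Oseledets line by $E^s(\omega,z)$. It is called
\emph{non-random} if it agrees $m$-almost everywhere with a line field that
depends only on $z$. We refer to \cite{LQ} for background.

\begin{thm}[Invariance principle \cite{Le,Cr,AV}]\label{t.invariance}
Let $\mu$ be an ergodic stationary measure with $\chi(\mu)=0$. Then $\mu$ is
$\Gamma$-invariant, and so is every stationary measure for the derivative action
on $\T^2\times\RP$ that projects to $\mu$.
\end{thm}

\begin{thm}[{\cite[Theorem 3.4]{BRH}}]\label{t.BRH}
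Let $\mu$ be an ergodic stationary measure with $\chi(\mu)>0$. Then either $E^s$
is non-random, or $\mu$ is $\Gamma$-invariant and is finitely supported or
absolutely continuous.
\end{thm}

The following is needed only for Corollary~\ref{c.mixing}.

\begin{thm}[{\cite[Theorem D]{Ch}, \cite[Theorem 1.1]{DD}}]\label{t.consequences}
Suppose that $\nu$ is uniform on its support and expanding on average. Then
every $\Gamma$-orbit is finite or dense. Further, for each $\beta\in(0,1)$ there
is $\eta>0$ such that, for $\PP$-almost every $\omega$ and some
$C_\omega<\infty$,
\[
 \Bigl|\int\phi\cdot(\psi\circ f^n_\omega)\,d\Leb-\int\phi\,d\Leb\int\psi\,d\Leb\Bigr|
 \ \leq\ C_\omega e^{-\eta n}\|\phi\|_{C^\beta}\|\psi\|_{C^\beta}
\]
for all $n\in\N$ and $\phi,\psi\in C^\beta(\T^2)$.
\end{thm}

\subsection{Entire stable curves}

Every element of $\cG$ extends to a biholomorphism of
$X=\C^2/\Z^2\simeq(\C^*)^2$, which we equip with the flat distance $d$. The
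\emph{stable set} of $p=(\omega,z)$ is
\[
 W(p)\ =\ \Bigl\{z'\in X\ \Big|\ \limsup_{n\to\infty}\tfrac1n
 \log d\bigl(f^n_\omega(z),f^n_\omega(z')\bigr)<0\Bigr\}.
\]
For fixed $\omega$, two stable sets are equal or disjoint.

\begin{thm}[Stable manifold theorem]\label{t.stable}
Let $\mu$ be an ergodic stationary measure on $\T^2$ with $\chi(\mu)>0$. There
are a set $\cR$ with $m(\cR)=1$ and a measurable family of injective holomorphic
immersions $\xi_p\colon\C\to X$, $p=(\omega,z)\in\cR$, such that
\begin{itemize}
\item[(1)] $\xi_p(0)=z$, the vector $\xi_p'(0)$ spans $E^s(p)$, and
$\xi_p(\C)=W(p)$;
\item[(2)] for every bounded set $D\subset\C$, the diameter of
$f^n_\omega(\xi_p(D))$ tends to zero.
\end{itemize}
\end{thm}

This is the random stable manifold theorem \cite[Chapter III]{LQ} in its
holomorphic form; see \cite[Section 2]{BLS} and \cite[Section 7]{CD1}. The
non-compactness of $X$ plays no role. The local stable discs are constructed in
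a fixed compact neighbourhood of $\T^2$, and $W(p)$ is the increasing union of
the preimages under $f^n_\omega$ of the local discs at $F^n(p)$. By contraction
and recurrence, this union contains infinitely many disjoint nested annuli of
modulus one around $z$, so it is biholomorphic to $\C$.

The next lemma is the argument behind Ushiki's theorem \cite{Us}.

\begin{lem}\label{l.ushiki}
If the images of two injective holomorphic immersions $\xi,\zeta\colon\C\to X$
have uncountably many points in common, then $\zeta(t)=\xi(at+b)$ for some
$a\neq0$ and $b$.
\end{lem}

\begin{proof}
The pairs $(s,t)$ with $\xi(s)=\zeta(t)$ have an accumulation point, at which
the two curves define the same germ. The germs of non-singular complex curves in
$X$ form a one-dimensional complex manifold, which is Hausdorff by the identity
theorem. Thus $\xi$ and $\zeta$ lift to open embeddings of $\C$ into the same
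connected Riemann surface $Z$. This surface maps non-trivially to $(\C^*)^2$, so
it is not compact, and by Liouville's theorem its universal cover is $\C$. The
embeddings lift to injective entire functions, which are affine. Hence both
embeddings are onto $Z$, and they differ by an automorphism of $\C$.
\end{proof}

\subsection{Groups acting on trees}

Consider a group acting without inversions on a simplicial tree. An element
either fixes a vertex or is \emph{loxodromic}, that is, it translates along an
axis with two ends. The group is \emph{non-elementary} if it contains two
loxodromic elements without a common end.

\begin{thm}[{\cite[Section I.6.5]{Se}, \cite{PV}}]\label{t.trees}
A finitely generated group without loxodromic elements fixes a vertex. A group
with a loxodromic element is non-elementary, or it preserves an end or a pair of
ends.
\end{thm}

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{MT}}]\label{t.walk}
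Let $\gamma_1,\gamma_2,\dots$ be independent with a common finitely supported
law, whose support generates a non-elementary group, and let $o$ be a vertex.
Then $\frac1n\operatorname{dist}(o,\gamma_1\cdots\gamma_no)$ converges almost
surely to a positive constant, and $\gamma_1\cdots\gamma_no$ converges almost
surely to a random end whose law has no atoms.
\end{thm}

The separability required in \cite{MT} holds after restriction to the countable
subtree spanned by the orbit of $o$.

\section{Basic properties of the shear group}\label{s.group}

Let $\cE\subset\cG$ be the subgroup of maps
\[
 (x,y)\ \mapsto\ (\pm x+ky+\varphi(y),\ \pm y+c),\qquad k\in\Z,\ c\in\R,
\]
with independent signs, and let $\cB=\cA\cap\cE$. An affine map lies outside
$\cB$ exactly when its second coordinate depends on $x$. Each element of $\cE$
has the form $b\circ S_\varphi$ with $b\in\cB$. Hence every $g\in\cG$ can be
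written as a \emph{reduced word}
\begin{equation}\label{e.word}
 g\ =\ a_nS_{\varphi_n}a_{n-1}\cdots a_1S_{\varphi_1}a_0,
\end{equation}
where $n\geq0$, the $\varphi_i$ are non-constant, $a_i\in\cA$, and
$a_1,\dots,a_{n-1}\notin\cB$.

\subsection{Growth along reduced words}

By a \emph{curve} we mean an entire map $\xi=(u,v)\colon\C\to\C^2$ with
$\xi(0)\in\R^2$. For $r>0$, let
\[
 |v|_r=\Bigl(\int_0^1|v(re^{2\pi i\theta})-v(0)|^2\,d\theta\Bigr)^{1/2},
 \qquad \|\xi\|_r=\max\{|u|_r,|v|_r\}.
\]
These seminorms are non-decreasing in $r$, and $\|\xi\|_r\to\infty$ unless $\xi$
is constant. We write $g\xi$ for the image of $\xi$ under a lift of $g\in\cG$ to
$\C^2$. It is again a curve, and $\|g\xi\|_r$ does not depend on the lift.

\begin{lem}\label{l.jensen}
For each non-constant real trigonometric polynomial $\varphi$ there is $C>0$
such that $|\varphi\circ v|_r\geq C^{-1}e^{4|v|_r}-C$ for all $r>0$ and all
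entire functions $v$ with $v(0)\in\R$.
\end{lem}

\begin{proof}
Since $\varphi$ is real, it has both positive and negative frequencies.
Therefore $|\varphi(w)|\geq C_0^{-1}e^{2\pi|\im w|}-C_0$ on $\C$ for some $C_0$.
The mean of $(\im v)^2$ over the circle of radius $r$ equals $|v|_r^2/2$. As
$s\mapsto\cosh\sqrt s$ is convex, Jensen's inequality shows that the mean of
$e^{4\pi|\im v|}$ is at least $\cosh(2\sqrt2\,\pi|v|_r)\geq\frac12e^{8|v|_r}$.
The claim follows from the triangle inequality in $L^2$, because
$|\varphi(v(0))|\leq\max_\R|\varphi|$.
\end{proof}

Fix a reduced word \eqref{e.word} with $n\geq1$, together with lifts of its
letters. Given a curve $\xi$, put $\xi_0=a_0\xi$ and
$\xi_i=a_iS_{\varphi_i}\xi_{i-1}$, so that $\xi_n=g\xi$. For $1\leq i\leq n$,
write $\xi_{i-1}=(u_i,v_i)$ and $w_i=u_i+\varphi_i\circ v_i$. Finally, set
\[
 v_0=u_1,\qquad v_{n+1}=w_n,\qquad t_i=|v_i|_r\quad(0\leq i\leq n+1).
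\]

\begin{prop}\label{p.growth}
There is a constant $C$, depending only on the word, such that the following
holds for all $\xi$ and $r$.
\begin{itemize}
\item[(1)] $C^{-1}\|\xi_i\|_r\leq\max\{t_i,t_{i+1}\}\leq C\|\xi_i\|_r$ for
$0\leq i\leq n$.
\item[(2)] Let $1\leq i\leq n$ and $t_i\geq C$. If $t_{i-1}\leq e^{t_i}$, then
$t_{j+1}\geq e^{t_j}$ for $i\leq j\leq n$. If $t_{i+1}\leq e^{t_i}$, then
$t_{j-1}\geq e^{t_j}$ for $1\leq j\leq i$.
\end{itemize}
\end{prop}

\begin{proof}
We have $\xi_i=a_i(w_i,v_i)$. For $1\leq i\leq n-1$, the condition
$a_i\notin\cB$ means that $v_{i+1}$ is an affine combination of $w_i$ and $v_i$
in which $w_i$ has a non-zero coefficient. Thus $\xi_i$ and $(v_i,v_{i+1})$
differ by a fixed invertible affine map of $\C^2$. The same holds for $i=0$ and
$i=n$ by definition, which proves (1).

It follows that $\varphi_i\circ v_i=w_i-u_i$ is a fixed affine combination of
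$v_{i-1},v_i,v_{i+1}$. By Lemma~\ref{l.jensen}, we obtain
$t_{i-1}+t_{i+1}\geq2e^{t_i}$ whenever $t_i$ is sufficiently large. This gives
(2) by induction.
\end{proof}

\begin{cor}\label{c.amalgam}
The group $\cG$ is the amalgamated product $\cA*_\cB\cE$. If
$g\in\cG\setminus\cE$, then the second coordinate of $g$ is non-constant on
every horizontal circle.
\end{cor}

\begin{proof}
For the first claim it suffices to see that a reduced word with $n\geq1$ is not
affine. Choose $\xi$ with $a_0\xi(t)=(0,t)$. Then $t_0=0$ and $t_1=r$, so
$\|g\xi\|_r\geq e^r/C$ for large $r$. For an affine map the growth would be
linear.

Since $\cE$ permutes the horizontal circles, we may multiply $g$ on both sides
by elements of $\cE$ when proving the second claim. We can thus assume
$a_0,a_n\notin\cB$. The case $n=0$ is clear. For $n\geq1$, take $\xi(t)=(t,c)$
with $c\in\R$. Then $t_1\geq r$ and $t_0=O(r)$, so for large $r$ we have
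$t_n\geq r$ and $t_{n+1}\geq e^{t_n}$. The second coordinate of $g\xi$ is an
affine combination of $v_{n+1}$ and $v_n$ in which $v_{n+1}$ has a non-zero
coefficient. Hence it is not constant.
\end{proof}

The first claim is an analogue of Jung's theorem. A similar decomposition for
the group generated by entire overshears of $\C^2$ was obtained by Ahern and
Rudin \cite{AR}, also by a growth argument.

\subsection{The tree and the subgroups of $\cG$}

By Corollary~\ref{c.amalgam}, $\cG$ acts on the Bass--Serre tree \cite{Se} whose
vertices are the cosets $g\cA$ and $g\cE$ and whose edges are the cosets $g\cB$.
Let $o$ be the vertex $\cA$, and let
$\ell(g)=\frac12\operatorname{dist}(o,go)$. This is the number $n$ in any
reduced word for $g$. It is subadditive and satisfies $\ell(g^{-1})=\ell(g)$.
The following parallels Lamy's description of groups of polynomial automorphisms
\cite{La}.

\begin{prop}\label{p.subgroups}
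If $\Gamma$ is non-affine, then it is conjugate to a subgroup of $\cE$, or
virtually cyclic, or non-elementary.
\end{prop}

\begin{proof}
We first show that the pointwise stabiliser of a ray is finite. Up to the action
of $\cG$, a ray contains a segment of length four with midpoint $o$. Its other
vertices are $a_j\cE$ and $a_jS_{\varphi_j}\cA$, $j=1,2$, where $a_j\in\cA$, the
$\varphi_j$ are non-constant and $a_1^{-1}a_2\notin\cB$. Suppose that $b$ fixes
this segment. Then $b_j=a_j^{-1}ba_j$ lies in $\cB$, say
$b_j(x,y)=(\epsilon x+ky+c',\epsilon'y+c)$ with $\epsilon,\epsilon'=\pm1$, and
$S_{\varphi_j}^{-1}b_jS_{\varphi_j}$ is affine. The latter means that
$\epsilon\varphi_j(y)-\varphi_j(\epsilon'y+c)$ is constant, which leaves
finitely many possibilities for $c$ modulo one. Denote the second coordinate of
$a_j^{-1}$ by $y_j$. We have shown that there are finitely many possibilities
for the map $(y_1,y_2)\circ b$. As $(y_1,y_2)\colon\T^2\to\T^2$ is a finite
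covering, there are finitely many possibilities for $b$.

If $\Gamma$ fixes a vertex, it is conjugate into $\cE$. Suppose that it fixes no
vertex and is not non-elementary. By Theorem~\ref{t.trees}, a subgroup $\Gamma'$
of index at most two fixes an end $\eta$ and contains a loxodromic element $g$,
which we may take to translate towards $\eta$. Signed translation length defines
a homomorphism $\Gamma'\to\Z$. Choose a vertex $v$ on the axis of $g$. The
kernel is the increasing union of the pointwise stabilisers in $\Gamma'$ of the
rays $[g^jv,\eta)$. These groups are finite and conjugate to each other, so they
all coincide. Hence the kernel is finite and $\Gamma$ is virtually cyclic.
\end{proof}

\section{Escape of entire curves under random composition}\label{s.escape}

This section contains the main step of the proof.

\begin{thm}\label{t.escape}
Suppose that $\Gamma$ is non-elementary, and let $\xi$ be a non-constant curve.
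Then for $\PP$-almost every $\omega$ there exists $r>0$ such that
$\limsup_{n\to\infty}\|f^n_\omega\xi\|_r=\infty$.
\end{thm}

Proposition~\ref{p.growth} cannot be applied directly to $f^n_\omega$, since
cancellations may produce shears of arbitrarily small amplitude, so that its
constant is not uniform in $n$. We shall apply it only to products of a fixed
length, and show that the size of the curve has a positive drift on a suitable
scale.

Let $\exp^j$ be the $j$-th iterate of the exponential function. The
\emph{height} $\hgt(s)$ of a number $s\geq0$ is the least integer $j\geq0$ with
$s\leq\exp^j(1)$. It is non-decreasing and satisfies $\hgt(e^s)=\hgt(s)+1$ for
$s>0$. We abbreviate $\hgt(\xi,r)=\hgt(\|\xi\|_r)$. The first lemma bounds the
possible loss of height, at the price of a slightly larger radius.

\begin{lem}\label{l.loss}
For every $g\in\cG$ there is a constant $\Theta$ such that, for all curves
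$\xi$, all $r>0$ and all $\delta\in(0,1]$ with
\begin{equation}\label{e.threshold}
 \hgt(\xi,r)\ \geq\ \Theta+\hgt(1/\delta),
\end{equation}
we have $\hgt(g\xi,(1+\delta)r)\geq\hgt(\xi,r)-2\ell(g)-2$.
\end{lem}

\begin{proof}
Let $s=\|g\xi\|_{(1+\delta)r}$, and use the maximum norm on $\C^2$. The
Cauchy--Schwarz inequality, applied to the Taylor series, gives
$|g\xi(t)-g\xi(0)|\leq s/\delta$ for $|t|\leq r$.

A fixed shear followed by a fixed affine map sends any ball of radius $R$ with
real centre into the ball of radius $Ce^{CR}$ around the image of that centre.
Hence there is $R_0\geq1$ such that $g^{-1}$ does the same with the radius
$\exp^{2\ell(g)+1}(R)$, for all $R\geq R_0$. We use this with
$R=\exp(\max\{R_0,s,1/\delta\})\geq s/\delta$ and obtain
\[
 \hgt(\xi,r)\ \leq\ 2\ell(g)+2+\max\{\hgt(R_0),\hgt(s),\hgt(1/\delta)\}.
\]
If \eqref{e.threshold} holds with $\Theta=2\ell(g)+3+\hgt(R_0)$, then the
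maximum must be $\hgt(s)$.
\end{proof}

The second lemma says that of two maps which point in different directions of
the tree, at least one increases the height. For $g,g'\in\cG$, let
\[
 L=\min\{\ell(g),\ell(g')\},\qquad
 J=1+\tfrac12\operatorname{dist}\bigl(o,[g^{-1}o,g'^{-1}o]\bigr),\qquad
 \Delta(g,g')=L-3J-4 .
\]

\begin{lem}\label{l.gain}
If $\Delta(g,g')>0$, then there is a constant $\Theta$ such that
\eqref{e.threshold} implies
\[
 \max\bigl\{\hgt(g\xi,(1+\delta)r),\ \hgt(g'\xi,(1+\delta)r)\bigr\}
 \ \geq\ \hgt(\xi,r)+\Delta(g,g').
\]
\end{lem}

\begin{proof}
Choose $k\in\cG$ with $\ell(k)\leq J$ such that $k^{-1}o$ lies on the geodesic
$[g^{-1}o,g'^{-1}o]$. Put $j=\ell(kg^{-1})$ and $n=\ell(g'g^{-1})$. Then
$\ell(g'k^{-1})=n-j$, and both $j$ and $n-j$ are at least $L-J\geq1$.
Concatenating reduced words for $g'k^{-1}$ and $kg^{-1}$ gives a word for
$g'g^{-1}$ with $n$ shears. It is reduced, as otherwise $\ell(g'g^{-1})<n$.

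We apply Proposition~\ref{p.growth} to this word, the curve $g\xi$ and the
radius $r'=(1+\delta)r$. The intermediate curves with indices $0$, $j$ and $n$
are fixed affine images of $g\xi$, $k\xi$ and $g'\xi$. So for some $C$ depending
only on $g$ and $g'$,
\[
 \|g\xi\|_{r'}\geq t_0/C,\qquad
 \max\{t_j,t_{j+1}\}\geq\|k\xi\|_{r'}/C,\qquad
 \|g'\xi\|_{r'}\geq t_{n+1}/C .
\]
By Lemma~\ref{l.loss}, $\hgt(k\xi,r')\geq\hgt(\xi,r)-2J-2$, and this is as large
as we wish if $\Theta$ is large. If $t_{j+1}\geq t_j$, part (2) of the
proposition gives $t_{n+1}\geq\exp^{n-j}(t_{j+1})$. Otherwise it gives
$t_0\geq\exp^j(t_j)$. Division by $C$ lowers the height of a large number by at
most one. Hence one of the two heights in question is at least
$\hgt(k\xi,r')+L-J-2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.escape}]
We apply Theorem~\ref{t.walk} to
$(f^n_\omega)^{-1}=\omega_0^{-1}\cdots\omega_{n-1}^{-1}$. Almost surely,
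$\ell(f^n_\omega)/n$ converges to a constant $\lambda>0$. Two independent walks
converge to different ends, so the geodesic between their positions stays at
bounded distance from $o$. Consequently
$\Delta(f^n_\omega,f^n_{\omega'})/n\to\lambda$ for almost every pair
$(\omega,\omega')$.

Let $D=2+2\max\{\ell(f)\mid f\in\supp\nu\}$, and fix $\eps>0$ with
$\kappa=\lambda/2-2\eps(\lambda/2+D)>0$. Choose $N$ such that two independent
samples $g,g'$ of $\nu^{*N}$ satisfy $\Delta(g,g')\geq\lambda N/2$ with
probability at least $1-\eps^2$. As $\nu^{*N}$ has finite support, one constant
$\Theta$ serves in Lemma~\ref{l.loss} for all its elements and in
Lemma~\ref{l.gain} for all such pairs.

Suppose that a curve $\zeta$ and numbers $r,\delta$ satisfy
\eqref{e.threshold}, and let $B$ be the set of $g\in\supp\nu^{*N}$ with
\[
 \hgt(g\zeta,(1+\delta)r)\ <\ \hgt(\zeta,r)+\lambda N/2 .
\]
By Lemma~\ref{l.gain}, no pair in $B\times B$ has $\Delta\geq\lambda N/2$.
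Therefore $\nu^{*N}(B)\leq\eps$. By Lemma~\ref{l.loss}, the elements of $B$
lower the height by at most $DN$.

Now let $r_0>0$, $r_{j+1}=(1+2^{-j})r_j$ and
$h_j=\hgt(f^{jN}_\omega\xi,r_j)$. Note that $r_j\leq8r_0$. Let $I_j$ be the
indicator of the event
\[
 h_j\geq\Theta+\hgt(2^j)\quad\text{and}\quad h_{j+1}<h_j+\lambda N/2 .
\]
Given $\omega_0,\dots,\omega_{jN-1}$, this event has probability at most $\eps$.
For $M>0$, the Azuma--Hoeffding inequality shows that
\begin{equation}\label{e.few}
 I_0+\dots+I_{j-1}\ \leq\ 2\eps j+M\qquad\text{for all }j\geq1
\end{equation}
outside a set of probability at most
$p_M=\sum_{j\geq1}\exp(-(\eps j+M)^2/(2j))$. This bound does not depend on
$r_0$, and it tends to zero as $M\to\infty$. Since $\hgt(2^j)=o(j)$ and $\xi$ is
non-constant, we can choose $r_0$ so large that
\[
 b_j\ :=\ h_0+\kappa Nj-(\lambda/2+D)NM\ \geq\ \Theta+\hgt(2^j)
 \qquad\text{for all }j\geq0 .
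\]
Assume \eqref{e.few}. If $h_i\geq b_i$ for all $i<j$, then each of the first $j$
steps starts above the threshold, and so
\[
 h_j\ \geq\ h_0+j\lambda N/2-(\lambda/2+D)N(I_0+\dots+I_{j-1})\ \geq\ b_j .
\]
By induction $h_j\geq b_j$ for all $j$. Thus
$\|f^{jN}_\omega\xi\|_{8r_0}\to\infty$ with probability at least $1-p_M$, and
the theorem follows by letting $M\to\infty$.
\end{proof}

\section{Stiffness: Proof of Theorem~\ref{t.stiff}}\label{s.stiff}

In the first two subsections, $\mu$ is an ergodic stationary measure with
$\chi(\mu)>0$, and $\cR$ and $\xi_p$ are given by Theorem~\ref{t.stable}. The
arguments are adapted from \cite{BRH} and \cite[Section 9]{CD1}. We give them in
full, as our setting is different from that of \cite{CD1}.

\subsection{A criterion for invariance}

Let $\cQ$ be the partition of $\Omega\times\T^2$ according to $\omega_0$. The
following version of a construction of Ma\~n\'e \cite{Ma} is proved in the
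appendix.

\begin{lem}\label{l.partition}
There is a countable measurable partition $\cP$ of finite entropy that refines
$\cQ$ and such that, for $m$-almost every $p=(\omega,z)$, the atom of
$\cP^\infty=\bigvee_{n\geq0}F^{-n}\cP$ containing $p$ lies in
$\{\omega\}\times W(p)$.
\end{lem}

\begin{prop}\label{p.criterion}
Suppose that some set $Y$ with $m(Y)=1$ meets $\{\omega\}\times W(\omega,z)$ in
an at most countable set, for $m$-almost every $(\omega,z)$. Then $\mu$ is
$\Gamma$-invariant.
\end{prop}

\begin{proof}
Let $\epsilon$ be the partition into points, and write $I(\cdot\mid\cdot)$ and
$H(\cdot\mid\cdot)$ for conditional information and entropy with respect to $m$.
By assumption, the conditional measures on the atoms of $\cP^\infty$ are purely
atomic. Hence $u=I(\epsilon\mid\cP^\infty)$ is finite almost everywhere. We have
$\cP^\infty=\cP\vee F^{-1}\cP^\infty$ and $\epsilon=\cQ\vee F^{-1}\epsilon$.
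Computing $I(\epsilon\mid F^{-1}\cP^\infty)$ by the chain rule, once through
$\cP^\infty$ and once through $F^{-1}\epsilon$, we get
\[
 I(\cP\mid F^{-1}\cP^\infty)+u\ =\ u\circ F+I(\cQ\mid F^{-1}\epsilon).
\]
Thus $u\circ F-u$ is integrable. Its integral vanishes, by the ergodic theorem
and Poincar\'e recurrence. Therefore
\[
 H(\cQ\mid F^{-1}\epsilon)\ =\ H(\cP\mid F^{-1}\cP^\infty)\ =\ h_m(F,\cP)
 \ \geq\ h_m(F,\cQ)\ =\ H(\cQ).
\]
This means that $\omega_0$ is independent of $F(\omega,z)$, and in particular of
the point $\omega_0(z)$. The law of this point is $\mu$, and its law given
$\omega_0=f$ is $f_*\mu$. So $f_*\mu=\mu$ for all $f\in\supp\nu$.
\end{proof}

\subsection{Tangencies between stable curves}

We need the fact that a holomorphic curve has only isolated tangencies with a
family of disjoint discs to which it does not belong \cite[Lemma 6.4]{BLS}. The
following form is sufficient.

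\begin{lem}\label{l.tangency}
Let $\psi\not\equiv0$ and $\eta_1,\eta_2,\dots$ be holomorphic on the unit disc,
with $\psi(0)=0$ and $0<|\eta_i|<1$. Then there is no sequence $s_i\to0$ with
$\eta_i(s_i)=\psi(s_i)$ and $\eta_i'(s_i)=\psi'(s_i)$.
\end{lem}

\begin{proof}
The gradient estimate for the positive harmonic function $\log(1/|\eta_i|)$
gives $|\eta_i'/\eta_i|\leq4\log(1/|\eta_i|)$ for $|s|\leq1/2$. If $k$ is the
order of $\psi$ at zero, then $|\psi'/\psi|\sim k/|s|$ and
$\log(1/|\psi|)\sim k\log(1/|s|)$ as $s\to0$. Hence $\psi$ violates this
inequality near zero.
\end{proof}

\begin{prop}\label{p.nonrandom}
If $\Gamma$ is non-elementary and $E^s$ is non-random, then $\mu$ is
$\Gamma$-invariant.
\end{prop}

\begin{proof}
Fix $p=(\omega,z)\in\cR$ and lift $\xi_p$ to a curve in $\C^2$. Suppose that
$(\omega',z)\in\cR$ and $W(\omega',z)=W(p)$. By Lemma~\ref{l.ushiki} and
Theorem~\ref{t.stable}(2), we then have $\|f^n_{\omega'}\xi_p\|_r\to0$ for every
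$r$. According to Theorem~\ref{t.escape}, this happens only for a null set of
$\omega'$. By Fubini's theorem, we can therefore fix a sequence $\omega'$ such
that
\[
 Y=\bigl\{(\omega,z)\in\cR\ \big|\ (\omega',z)\in\cR,\
 E^s(\omega,z)=E^s(\omega',z),\ W(\omega,z)\neq W(\omega',z)\bigr\}
\]
has full measure. We claim that $Y$ satisfies the hypothesis of
Proposition~\ref{p.criterion}.

Let $(\omega,z)\in\cR$ and $\xi=\xi_{(\omega,z)}$, and suppose that
$T=\{t\in\C\mid(\omega,\xi(t))\in Y\}$ is uncountable. For $t\in T$, let
$\zeta_t=\xi_{(\omega',\xi(t))}$. By Lemma~\ref{l.ushiki}, $\xi$ is a
reparametrisation of $\xi_{(\omega,\xi(t))}$. So $\xi$ and $\zeta_t$ are tangent
at $\xi(t)$, and by the same lemma their germs at this point are different. The
pairs $(t,\zeta_t)$ form an uncountable subset of a separable metrisable space,
where entire maps carry the topology of locally uniform convergence. Hence there
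are $t_0\in T$ and $t_i\in T\setminus\{t_0\}$ with $t_i\to t_0$ and
$\zeta_{t_i}\to\zeta_{t_0}$.

Choose holomorphic coordinates $(s,w)$ centred at $\xi(t_0)$ in which the germ
of $\zeta_{t_0}$ is $\{w=0\}$. After rescaling, $\xi$ is near $t_0$ the graph of
a function $\psi\not\equiv0$ over the unit disc. For large $i$, the curve
$\zeta_{t_i}$ is near $0$ the graph of a function $\eta_i$ over the same disc,
with $|\eta_i|<1$. These graphs are tangent at $\xi(t_i)=(s_i,\psi(s_i))$, where
$0\neq s_i\to0$. In particular, $\eta_i(s_i)\neq0$ for large $i$.

If $\eta_i$ had a zero, then the images of $\zeta_{t_i}$ and $\zeta_{t_0}$ would
meet. Being stable sets for the same sequence $\omega'$, they would coincide. By
Lemma~\ref{l.ushiki} and injectivity, the two curves would have the same germ at
the common point, so that $\eta_i\equiv0$, which is false. Thus $\eta_i$ has no
zeros, contradicting Lemma~\ref{l.tangency}.
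\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t.stiff}]
We may assume that the stationary measure $\mu$ is ergodic. By
Theorem~\ref{t.invariance}, we may also assume $\chi(\mu)>0$. Then $\Gamma$ is
not conjugate into $\cE$, since the derivatives of elements of $\cE$ are upper
triangular with diagonal entries $\pm1$, and their products grow at most
linearly. By Proposition~\ref{p.subgroups}, two cases remain.

If $\Gamma$ is virtually cyclic, then it has subexponential growth, so all
bounded $\nu$-harmonic functions on $\Gamma$ are constant by Avez's theorem
\cite{Av}. Applying this to $g\mapsto\int\phi\,d(g_*\mu)$ for continuous $\phi$
shows that $\mu$ is invariant. If $\Gamma$ is non-elementary, invariance follows
from Theorem~\ref{t.BRH} and Proposition~\ref{p.nonrandom}.
\end{proof}

\section{Groups containing twists}\label{s.twists}

Twists play the role that parabolic automorphisms have in \cite{CD2,CD3}, and
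the first subsection follows the ideas of those papers. We shall repeatedly use
one observation. The $n$-th iterate of $(x,y)\mapsto(x+\tau(y),y)$ has
derivative $\left(\begin{smallmatrix}1&n\tau'(y)\\0&1\end{smallmatrix}\right)$,
so where $\tau'(y)\neq0$ only the horizontal direction is recurrent. By
Poincar\'e recurrence we obtain:
\begin{itemize}
\item[($*$)] if a probability measure on $\T^2\times\RP$ is invariant under a
twist, then over the set where $\tau'\neq0$ it is carried by the directions
tangent to the circles of the twist.
\end{itemize}

\subsection{Classification and expansion: Proof of Theorem~\ref{t.twists}}

Let the two twists be given by $g_j\in\cG$ and functions $\tau_j$, $j=1,2$, and
let $y_j\colon\T^2\to\T^1$ be the second coordinate of $g_j$. As the families of
circles differ, $g_2g_1^{-1}\notin\cE$. By Corollary~\ref{c.amalgam}, each of
the analytic maps $y_1,y_2$ is non-constant on every fibre of the other. So a
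fibre of $y_1$ meets a fibre of $y_2$ in a finite set, and $dy_1\wedge dy_2$ has
finitely many zeros on each fibre.

\medskip\noindent
(i) By Theorem~\ref{t.stiff}, stationary measures are invariant. An ergodic
invariant measure with an atom is uniform on a finite orbit. It remains to show
that every non-atomic invariant probability measure $\mu$ equals $\Leb$, which
also implies that $\Leb$ is ergodic.

Let $U_j$ be the union of the fibres of $y_j$ on which $\tau_j$ is irrational.
Its complement consists of countably many fibres. Hence the complement of
$U_1\cup U_2$ is countable, and $\mu(U_1\cup U_2)=1$. By unique ergodicity of
irrational rotations, the conditional measures of $\mu$ on the fibres in $U_j$
are the Lebesgue measures in the coordinates $g_j$. It follows that the image of
$\mu|_{U_1}$ under $y_2$ is absolutely continuous, and in particular
$\mu(U_1\setminus U_2)=0$. The same holds with the indices exchanged, so
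$\mu(U_1)=\mu(U_2)=1$ and both marginals are absolutely continuous. Therefore
\[
 \mu\ =\ (\rho_1\circ y_1)\,\Leb\ =\ (\rho_2\circ y_2)\,\Leb
\]
for some densities $\rho_j$ on $\T^1$. Every fibre of $y_1$ contains a point
near which $(y_1,y_2)$ are coordinates. Thus $\rho_1$ is almost everywhere
constant near every point of $\T^1$, and $\mu=\Leb$.

\medskip\noindent
(ii) At Lebesgue almost every point, both $\tau_j'$ are non-zero and the two
circles are transverse. By ($*$), no $\Gamma$-invariant probability measure on
$\T^2\times\RP$ projects to $\Leb$. A stationary measure with this projection
exists, by averaging. So Theorem~\ref{t.invariance} yields $\chi(\Leb)>0$.

\medskip\noindent
(iii) Suppose that for every $N$ there is a unit tangent vector at which
\eqref{e.expanding} fails. Average the laws of the first $N$ positions of the
random walk on $\T^2\times\RP$ started at this vector, pass to a limit and take
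a suitable ergodic component. This gives an ergodic stationary measure $\hat\mu$
with
\[
 \sum_f\nu(f)\int\log\|Df(z)v\|\,d\hat\mu(z,v)\ \leq\ 0,
\]
where directions are represented by unit vectors. Its projection $\mu$ is
ergodic and invariant. We claim that $\hat\mu$ is invariant too. If
$\chi(\mu)=0$, this is Theorem~\ref{t.invariance}. If $\chi(\mu)>0$, the ergodic
theorem shows that $v\in E^s(\omega,z)$ for $(\PP\times\hat\mu)$-almost every
$(\omega,z,v)$. Then $E^s$ is a non-random equivariant line field, and $\hat\mu$
is the lift of the invariant measure $\mu$ to its graph, which proves the claim.
By (i) and the proof of (ii), $\mu$ must be carried by a finite orbit, and this
orbit is degenerate. \qed

\subsection{Random standard maps: Proof of Theorem~\ref{t.standard}}

We have $f_i=a\circ S_{-\psi_i}$, where $\psi_i(y)=K_i\sin(2\pi y)+c_i$ and
$a(x,y)=(y,2y-x)$. Since $a\notin\cB$ and $K_1\neq0$, we get $\ell(f_1^n)=n$.
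Hence $\Gamma$ fixes no vertex of the tree and is non-affine.

Next, we find a shear $S_\tau\in\Gamma$ with non-constant $\tau$. If
$K_i\neq K_1$ for some $i$, we take $S_\tau=f_i^{-1}f_1$, so that
$\tau=\psi_i-\psi_1$. Otherwise, let $c=c_2-c_1\notin\Z$. Then $\Gamma$ contains
the translations
\[
 T=f_2^{-1}f_1\colon(x,y)\mapsto(x+c,y),\qquad
 T'=f_2f_1^{-1}\colon(x,y)\mapsto(x,y+c),
\]
and a direct computation gives $T'^{-1}f_1^{-1}Tf_1=S_\tau$ with
\[
 \tau(y)\ =\ 2c+K_1\bigl(\sin(2\pi(y+c))-\sin(2\pi y)\bigr).
\]
In both cases the zero set $Z$ of $\tau'$ consists of two points at distance
$1/2$, and $\Gamma$ also contains the vertical twist
$f_1S_\tau f_1^{-1}\colon(x,y)\mapsto(x,y-\tau(x))$. So
Theorem~\ref{t.twists} applies.

It remains to locate the degenerate orbits. Let $O$ be one, and let $\hat\mu$ be
an invariant probability measure on $O\times\RP$. All fibres have the same
positive mass. Suppose first that all $K_i$ are equal and $2c\notin\Z$. Using
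$T$ and $T'$, we find a point of $O$ with both coordinates outside $Z$. By
($*$), over this point $\hat\mu$ is carried both by the horizontal and by the
vertical direction, which is absurd.

In all other cases $\tau'$ is a multiple of $\cos(2\pi y)$, so that
$Z=\{1/4,3/4\}$. Suppose that the second coordinate of some $z\in O$ lies
outside $Z$, and write
\[
 f_1^n(z)=(x_{n-1},x_n),\qquad Df_1^n(z)(1,0)=(\delta_{n-1},\delta_n).
\]
By ($*$) and invariance, over $f_1^n(z)$ the measure $\hat\mu$ is carried by the
direction of $(\delta_{n-1},\delta_n)$. Applying ($*$) again, we see that
$\delta_n=0$ whenever $x_n\notin Z$. Therefore
\[
 \delta_{n+1}-2\delta_n+\delta_{n-1}\ =\ 2\pi K_1\cos(2\pi x_n)\,\delta_n\ =\ 0
 \qquad\text{for all }n\geq0,
\]
and $\delta_n=-n$. This is impossible when $n$ is the period of $z$. Hence all
second coordinates of points of $O$ lie in $Z$. As $f_1(O)=O$, so do all first
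coordinates, and $O\subset\{1/4,3/4\}^2$.

If this set contains no orbit, then $\nu$ is expanding on average by
Theorem~\ref{t.twists}(iii). Conversely, at its four points all the maps $f_i$
have the derivative $\left(\begin{smallmatrix}0&1\\-1&2\end{smallmatrix}\right)$,
which fixes $(1,1)$. So \eqref{e.expanding} fails on any orbit contained in it.
\qed

\medskip
In the situation of Corollary~\ref{c.mixing}, every orbit is invariant under the
translation by $(c,0)$ with $0<c<1/2$, and hence is not contained in
$\{1/4,3/4\}^2$. The corollary thus follows from Theorems~\ref{t.standard}
and~\ref{t.consequences}.

\section{Questions and final remarks}\label{s.questions}

\subsection{Groups without twists}

Theorem~\ref{t.stiff} reduces the study of stationary measures to that of
invariant ones, but we have classified the latter only in the presence of
twists. For a general non-elementary subgroup of $\cG$, our arguments do not
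exclude non-atomic invariant measures with vanishing exponents.
\begin{itemize}
\item Is $\Leb$ the only non-atomic invariant probability measure of every
non-elementary subgroup of $\cG$? Is its top exponent always positive?
\end{itemize}

\subsection{More general shears and noise}

Lemma~\ref{l.loss} uses that trigonometric polynomials have exponential type.
Finiteness of $\supp\nu$ enters in the choice of $\Theta$ in
Section~\ref{s.escape} and in the entropy computation of
Proposition~\ref{p.criterion}.
\begin{itemize}
\item Does Theorem~\ref{t.stiff} extend to shears with arbitrary entire
profiles, or to measures $\nu$ with infinite support?
\end{itemize}

\subsection{Rates}

Expansion on average was obtained by contradiction, so we have no estimate for
the number $N$ in \eqref{e.expanding}.
\begin{itemize}
\item How do the Lyapunov exponent and the mixing rate in
Corollary~\ref{c.mixing} behave as $c\to0$, when $K$ is small and fixed?
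\end{itemize}

\section*{Appendix: Proof of Lemma~\ref{l.partition}}

Let $\theta=e^{-\chi/2}$. For almost every $p=(\omega,z)$, put
\[
 \alpha(p)=\|D\omega_0(z)|_{E^s(p)}\|,\qquad
 A(p)=\sum_{j\geq0}\theta^{-j}\,\|Df^j_\omega(z)|_{E^s(p)}\|\ \in\ [1,\infty).
\]
Then $A=1+\theta^{-1}\alpha\cdot(A\circ F)$. Hence
$\alpha\cdot(A\circ F)\leq\theta A$, and there is $M>1$ with
$M^{-1}\leq(A\circ F)/A\leq M$. We take $M$ to be also a Lipschitz constant on
$\T^2$ for the maps in $\supp\nu$, and fix $b\geq2$ with
$M^{2/b}\leq\theta^{-1/2}$. Write $A_n=A(F^n(p))$ and
$\alpha_n=\alpha(F^n(p))$. Below, $C$ denotes constants that depend only on
$\nu$ and $\chi$.

\medskip\noindent\textbf{Claim.} \emph{If $\delta>0$ is small enough and
$z'\in\T^2$ satisfies $d(f^n_\omega(z),f^n_\omega(z'))\leq\delta A_n^{-b}$ for
all $n\geq0$, then $z'\in W(p)$.}

\medskip
Let $w_n\in\R^2$ be the short vector from $f^n_\omega(z)$ to $f^n_\omega(z')$,
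and let $w_n^*=\sup_{j\geq n}|w_j|$. Denote by $s_n$ and $u_n$ the lengths of
the components of $w_n$ along $E^s(F^n(p))$ and along its orthogonal complement.
Since area is preserved, Taylor's formula gives
\[
 s_{n+1}\leq\alpha_ns_n+Cu_n+C|w_n|^2,\qquad
 u_n\leq\alpha_nu_{n+1}+C|w_n|^2 .
\]
The second inequality implies $u_n/A_n\leq\theta u_{n+1}/A_{n+1}+C|w_n|^2$.
Moreover,
\[
 |w_{n+j}|\ \leq\ \delta\min\{1,M^jA_n^{-b}\}\ \leq\ \delta\,(M^jA_n^{-b})^{2/b}
 \ \leq\ \delta\,\theta^{-j/2}A_n^{-2}.
\]
Together these yield
\[
 u_n\ \leq\ CA_n\sum_{j\geq0}\theta^j|w_{n+j}|^2\ \leq\ C\delta\,w_n^*/A_n .
\]
Inserting this into the first inequality, we get
$A_{n+1}s_{n+1}\leq\theta A_ns_n+C\delta w_n^*$. Let
$s_n^*=\sup_{j\geq n}A_js_j\leq\delta$. Then $w_n^*\leq s_n^*+C\delta w_n^*$, so
$w_n^*\leq2s_n^*$ for small $\delta$. It follows that
$s_{n+1}^*\leq(\theta+2C\delta)s_n^*$. For small $\delta$ this gives exponential
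decay of $|w_n|$, which proves the claim.

\medskip
Choose $R$ such that $\Lambda=\{A\leq R\}$ has positive measure, and let
$\Lambda_k$ be the set of points of $\Lambda$ with first return time $k$. By
Kac's lemma, $\sum_kk\,m(\Lambda_k)=1$. Cut $\Lambda_k$ into pieces whose
projections to $\T^2$ have diameter at most $\delta M^{-k}(RM^k)^{-b}$. This can
be done with at most $C_1^k$ pieces, for some $C_1$ independent of $k$. These
pieces and the complement of $\Lambda$ form a partition, which has finite
entropy because the return time has finite mean. Let $\cP$ be its join with
$\cQ$.

Suppose that $p=(\omega,z)$ is typical and that $(\omega',z')$ lies in the same
atom of $\cP^\infty$. Then $\omega'=\omega$. If $F^n(p)\in\Lambda_k$ and
$0\leq j<k$, we have
\[
 d\bigl(f^{n+j}_\omega(z),f^{n+j}_\omega(z')\bigr)\ \leq\ \delta(RM^k)^{-b}
 \ \leq\ \delta A_{n+j}^{-b}.
\]
So the claim applies from the first visit to $\Lambda$ onwards, and
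$z'\in W(p)$. \qed

\end{document}
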